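\documentclass[12pt]{article}
\usepackage{amssymb,amsthm}
\usepackage[leqno]{mathtools}
\usepackage{hyperref}

\newcommand\bR{{\mathbb R}}
\newcommand\bC{{\mathbb C}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\bE{{\mathbb E}}
\newcommand\bP{{\mathbb P}}
\newcommand\cD{{\mathcal D}}
\newcommand\cK{{\mathcal K}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cR{{\mathcal R}}
\newcommand\cU{{\mathcal U}}
\newcommand\cV{{\mathcal V}}
\newcommand\fA{{\mathfrak A}}
\newcommand\fK{{\mathfrak K}}
\newcommand\fb{{\mathfrak b}}
\newcommand\St{{\rm St}}
\newcommand\mes{\operatorname{mes}}
\newcommand\supp{\operatorname{supp}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Ran{\operatorname{Ran}}
\newcommand\Div{\operatorname{div}}
\newcommand\curl{\operatorname{curl}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\en[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
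\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newenvironment{claim}{\refstepcounter{equation}\begin{trivlist}
\item[\hskip\labelsep{\rm(\theequation)}]}{\end{trivlist}}

\begin{document}

\title{Two-term spectral asymptotics for elliptic systems and for the Stokes operator in almost every domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider coercive elliptic systems with constant coefficients, of any order and with characteristics of any multiplicity, and also the Stokes operator. For almost every smooth bounded domain in $\bR^n$ we derive two-term asymptotics of the eigenvalue counting function, with no assumption on the billiard. For almost every domain of class $C^k$ the remainder is $O(\lambda^{n-1-\delta})$ with an explicit $\delta>0$, and the exceptional set does not depend on the coefficients of the system.
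\end{abstract}

\section{Introduction}

The two-term asymptotics
\begin{equation}
N(\Omega,\lambda)=\kappa_0\lambda^n\mes\Omega+\lambda^{n-1}\int_{\partial\Omega}\kappa_1(\nu)\,dS+o(\lambda^{n-1})
\label{0-1}
\end{equation}
for the number of eigenfrequencies below $\lambda$ of a body $\Omega\subset\bR^n$ with inner normal $\nu$ was predicted by Weyl \cite{We}. For the Laplacian it was proved in \cite{Iv1}, provided the periodic billiard trajectories have measure zero. This holds for generic domains \cite{PS} and, according to the recent preprint \cite{Pl}, for all smooth planar ones. Operators of higher order and systems were treated in \cite{Va,SV,CFLV}; see also the survey \cite{Iv2}.

For systems, however, these results remain conditional. Rays split at every reflection, and one has to assume that the resulting branching billiard has few periodic and few dead-end trajectories. Moreover, the usual assumption of constant multiplicity fails for typical crystals, both in elasticity and in optics. The Stokes operator presents a further difficulty, because the pressure makes it non-local. Its leading term was found in \cite{Me,Ba}. In the plane it is equivalent to the buckling problem, for which the second term is conjectured in \cite{BLPS} and verified there for balls. To our knowledge (\ref{0-1}) has not been established for a dense set of domains either for anisotropic elasticity or for the Stokes operator. So even the generic form of Weyl's conjecture has been open for them:

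\begin{conjecture}\label{conj}
For a typical smooth bounded domain, (\ref{0-1}) holds

(i) for every coercive elliptic system with constant coefficients;

(ii) for the Stokes operator.
\end{conjecture}

We prove both statements, with ``typical'' understood in the sense of measure, and we obtain better remainders than (\ref{0-1}) asks for.

Let $n\ge2$, $m\ge1$, and let $E$ be a finite-dimensional Hermitian space. For $E$-valued functions on an open set $U$ consider the form
\begin{equation}
a_U[u,v]=\int_U\sum_{|\alpha|=|\beta|=m}\langle a_{\alpha\beta}\partial^\beta u,\partial^\alpha v\rangle\,dx,\qquad a_{\alpha\beta}=a_{\beta\alpha}^*,
\label{0-2}
\end{equation}
with constant coefficients, and put $a_U[u]=a_U[u,u]$. A \emph{boundary condition} assigns to each open set $U$ with $C^{m+1}$ boundary a closed subspace $\cV(U)$, with $H^m_0(U)\subset\cV(U)\subset H^m(U)$. We require it to be local and independent of coordinates. Namely, there must be a smooth representation $\sigma$ of $GL(n,\bR)$ in $E$, in which positive dilations act as scalars, such that

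\begin{claim}\label{0-3}
If $\Theta:W\to W'$ is a $C^{m+1}$ diffeomorphism of open sets, $\Theta(U\cap W)=U'\cap W'$, $\chi\in C_0^\infty(W)$ and $u\in\cV(U')$, then $\chi\,\sigma(D\Theta)^{-1}(u\circ\Theta)\in\cV(U)$.
\end{claim}

The form $a$ is \emph{coercive} if there is $c>0$ such that for all half-spaces $H$
\begin{equation}
a_H[u]\ge c\|\nabla^mu\|^2\qquad\forall u\in\cV(H).
\label{0-4}
\end{equation}
For given $\cV$ the coercive forms make up an open subset $\fA$ of a finite-dimensional space. We denote by $A_U$ the self-adjoint operator of the form $a_U$ with domain $\cV(U)$, and by $N(U,\lambda)$ the number of its eigenvalues below $\lambda^{2m}$. As usual,
\begin{equation*}
\kappa_0=(2\pi)^{-n}\int\#\Bigl\{\text{eigenvalues of }\sum a_{\alpha\beta}\xi^{\alpha+\beta}\text{ below }1\Bigr\}\,d\xi .
\end{equation*}
The continuous function $\kappa_1$ on the unit sphere is defined by (\ref{3-7}) in terms of the half-space problem.

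\begin{remark}\label{rem-0-1}
(i) One can take $\cV=H^m\cap H^j_0$ with $0\le j\le m$ and trivial $\sigma$. This includes clamped, hinged and free plates. By Korn's inequality it also includes clamped and free elastic bodies with an arbitrary positive definite elasticity tensor.

(ii) For $m=1$, $E=\bC^n$ one can require that the normal component of a vector field, or the tangential component of a covector field, vanish on the boundary.

(iii) The last condition covers a perfectly conducting cavity in $\bR^3$ filled with a crystal with constant real positive definite tensors $\boldsymbol\varepsilon,\boldsymbol\mu$. Give $E=\bC^3$ the inner product defined by $\boldsymbol\varepsilon$ and take $a[u]=\|\boldsymbol\mu^{-1/2}\curl u\|^2+\|\Div\boldsymbol\varepsilon u\|^2$. A linear change of variables reduces (\ref{0-4}) to the identity $\|\curl u\|^2+\|\Div u\|^2=\|\nabla u\|^2$ on $\cV(H)$. The counting function of $a$ is the sum of those of the Maxwell operator and of the Dirichlet problem for $-\Div\boldsymbol\varepsilon\nabla$ (see \cite{BS}). So asymptotics for the Maxwell operator follow by subtraction.
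\end{remark}

Next we explain ``almost every domain''. Let $m+1\le k\le\infty$ and let $\Omega$ be any bounded connected domain of class $C^k$. Let $\cU^k$ be the open set of those real $\eta\in C^k(\bar\Omega)$ for which $x\mapsto e^{\eta(x)}x$ is an embedding of $\bar\Omega$, and put
\begin{equation}
\Omega_\eta=\{e^{\eta(x)}x:\ x\in\Omega\}.
\label{0-5}
\end{equation}
A property holds for \emph{almost every} $\eta\in\cU^k$ if it fails only on a Haar null, or shy, set \cite{Ch,HSY}. This means that the exceptional set lies in a Borel set all of whose translates have measure zero for one compactly supported probability measure on $C^k(\bar\Omega)$. Our measure is given by (\ref{2-3}). Finally, put
\begin{equation*}
{\sf R}(\Omega,\lambda)=N(\Omega,\lambda)-\kappa_0\lambda^n\mes\Omega-\lambda^{n-1}\int_{\partial\Omega}\kappa_1(\nu)\,dS.
\end{equation*}

The results are the following two theorems.

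\begin{theorem}\label{thm-0-2}
Let the boundary condition $\cV$ and the domain $\Omega$ be fixed.

{\rm(i)} Let $m+1\le k<\infty$. Then for almost every $\eta\in\cU^k$, simultaneously for all $a\in\fA$,
\begin{equation}
{\sf R}(\Omega_\eta,\lambda)=O(\lambda^{n-1-\delta})\qquad\text{for every }\ \delta<\frac{n-1}{6k+4(n-1)}.
\label{0-6}
\end{equation}

{\rm(ii)} Let $k=\infty$ and let $\Psi(\lambda)=\lambda^{o(1)}$ be a given positive function. Then for almost every $\eta\in\cU^\infty$, simultaneously for all $a\in\fA$,
\begin{equation}
{\sf R}(\Omega_\eta,\lambda)=O\bigl(\lambda^{n-1}/\Psi(\lambda)\bigr).
\label{0-7}
\end{equation}
\end{theorem}

The Stokes operator is the operator of the form $\|\nabla u\|^2$ on the space $\{u\in H_0^1(U;\bC^n):\Div u=0\}$. Let $N^\St(U,\lambda)$ be the number of its eigenvalues below $\lambda^2$, and let $\kappa_0^\St=(n-1)(2\pi)^{-n}\mes\{|\xi|<1\}$.

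\begin{theorem}\label{thm-0-3}
There is a constant $\kappa_1^\St$, depending only on $n$, such that for $2\le k<\infty$ and almost every $\eta\in\cU^k$
\begin{equation}
N^\St(\Omega_\eta,\lambda)=\kappa_0^\St\lambda^n\mes\Omega_\eta+\kappa_1^\St\lambda^{n-1}\mes_{n-1}\partial\Omega_\eta+O(\lambda^{n-1-\delta})
\label{0-8}
\end{equation}
for every $\delta<(n-1)/(14k+10(n-1))$. For $k=\infty$ and a given $\Psi(\lambda)=\lambda^{o(1)}$ the same holds with the remainder $O(\lambda^{n-1}/\Psi(\lambda))$. Moreover,
\begin{equation}
\kappa_1^\St=-\frac1{4\pi}-\frac1{\pi^2}\quad\text{if }n=2,\qquad\kappa_1^\St=-\frac3{16\pi}\quad\text{if }n=3.
\label{0-9}
\end{equation}
\end{theorem}

\begin{remark}\label{rem-0-4}
(i) If $\Omega$ is the unit ball, the domains $\Omega_\eta$ are all $C^k$ domains strictly star-shaped with respect to the origin, the convex ones among them. In general, the angular part of the position of the boundary is arbitrary and only its radial part has to be typical. A Haar null set has no interior points, so the domains for which our asymptotics hold are dense among all $C^k$ domains, $k\le\infty$, of any topological type. The method does not decide whether an individual domain is exceptional, and we do not claim that the exponents are optimal.

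(ii) For $n=2$ the stream function identifies the form domain of the buckling problem with a subspace of finite codimension in that of the Stokes operator. So Theorem \ref{thm-0-3} gives the second term for the buckling problem in almost every planar domain.

(iii) The nearest results of other kinds concern the Laplacian: two-term asymptotics of Riesz means in all Lipschitz domains \cite{FL}, and a logarithmic improvement of the remainder for predominant metrics on closed manifolds \cite{CG}.

(iv) Several devices below are borrowed. The iteration of the Caccioppoli and Poincar\'e inequalities is as in \cite{BH}, and decay of singular values was used to bound spectral shifts in \cite{HK}. The dyadic cubes go back to \cite{Co}. Combining a rank estimate with the bounded differences inequality is familiar from random matrices \cite{GL}, and trading a shift of the spectral parameter for a common shift of all random variables is Wegner's idea \cite{Weg}. The locality estimate combines the methods of \cite{CT} and \cite{CGT}.
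\end{remark}

\paragraph{Plan of the paper.}
Section \ref{sect-1} describes the geometry of large domains and shows that a bounded spectral subspace is locally almost finite-dimensional.

In Section \ref{sect-2} we show that a change of the boundary in one cell changes the remainder by little more than the area of that cell, measured in wavelengths. Under a random deformation the remainder is therefore close to its mean. A common shift of the random variables is a dilation, so this mean hardly changes when we average over $\lambda$. It follows that the counting function is almost surely close to its own mollification.

In Section \ref{sect-3} we calculate the mollified counting function for every domain and prove Theorem \ref{thm-0-2}. In Section \ref{sect-4} we obtain the Stokes operator as a limit of Lam\'e operators and prove Theorem \ref{thm-0-3}.

\section{Geometry and Local Analysis}\label{sect-1}

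\subsection{Geometry}

\subsubsection{}
By (\ref{0-3}), compactly supported functions are dense in $\cV(U)$, and translations and dilations respect the spaces $\cV$. Hence
\begin{equation}
N(LU,\mu)=N(U,L\mu).
\label{1-1}
\end{equation}
So we will work with $\mu\asymp1$ in the domains $LD$, where $L\gg1$ and $D\in\cD$. Here $\cD$ is the family of all $\Omega_\eta$ with $\eta$ in a fixed compact subset of $\cU^{m+1}$. These domains are uniformly bounded and uniformly of class $C^{m+1}$.

We treat two cases together.

\medskip
\noindent{\bf(E)} The form $a$ belongs to a fixed compact set $\fK\subset\fA$. In this case we put $M=1$ and $\en u=\|u\|_{H^m}$.

\medskip
\noindent{\bf(L)} $m=1$, $E=\bC^n$, $\cV=H^1_0$, $\sigma$ is the standard representation, and
\begin{equation}
a[u]=\|\nabla u\|^2+M^2\|\Div u\|^2,\qquad1\le M\le L^3.
\label{1-2}
\end{equation}
In this case we put $\en u=\|u\|_{H^1}+M\|\Div u\|$.

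\medskip
Constants $C,c>0$ may depend on $\cD$, $\cV$, $\fK$, but not on $L$ or $M$. We write $X\lesssim Y$ if $|X|\le CY\log^KL$ with $K$ depending only on $n$. A quantity is \emph{negligible} if it is $O(L^{-s})$ for every $s$.

\subsubsection{}
A \emph{bent half-space} is a set $\Theta(H)$, where $H$ is a half-space and $\Theta$ is a volume-preserving $C^{m+1}$ diffeomorphism of $\bR^n$ with
\begin{equation}
\|D\Theta-I\|_{C^m(\bR^n)}\le\varepsilon\le\varepsilon_0 .
\label{1-3}
\end{equation}
Here $\varepsilon_0$ is a small constant. The \emph{model sets} are $\bR^n$, the bent half-spaces and the domains $LD$.

Near its point $y$ the boundary of $LD$ is a graph over the tangent plane. The derivatives of orders $2,\dots,m+1$ of the graph function are $O(L^{-1})$. Multiplying this function by a cutoff of scale $\ell$, we obtain

\begin{claim}\label{1-4}
Let $1\le\ell\le cL$, and take orthonormal coordinates with origin $y$ and $e_n=\nu(y)$. In the ball $B(y,\ell)$ the domain $LD$ coincides with $\Theta(\{x_n>0\})$, where $\Theta(x)=(x',x_n+\gamma(x'))$, $\gamma(0)=0$, and (\ref{1-3}) holds with $\varepsilon=C\ell/L$.
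\end{claim}

Consequently, to each unit cube $q$ meeting a model set $U$ we can attach a \emph{cell} $P_q$ with $U\cap3q\subset P_q\subset U$. It is a cube of side $\asymp1$, or the image of such a cube under a map satisfying (\ref{1-3}).

\begin{proposition}\label{prop-1-1}
{\rm(i)} Let $U=\Theta(H)$ be a bent half-space, $Tu=u\circ\Theta$ and $J=\sigma(D\Theta)^{-1}T$. Then $J$ maps $\cV(U)$ onto $\cV(H)$, $\en{Ju}\asymp\en u$, and
\begin{equation}
\|Ju-Tu\|\le C\varepsilon\|u\|,\qquad|a_H[Ju,Jv]-a_U[u,v]|\le C\varepsilon\|u\|_{H^m}\|v\|_{H^m}.
\label{1-5}
\end{equation}

{\rm(ii)} There is a constant $b\ge1$ such that for all model sets and $u\in\cV(U)$
\begin{equation}
\fb_U[u]:=a_U[u]+b\|u\|^2\ge\|u\|^2+c\en u^2 .
\label{1-6}
\end{equation}
\end{proposition}

\begin{proof}
(i) Apply (\ref{0-3}) to $\Theta$ and $\Theta^{-1}$, and use the chain rule. In case (L) we have $\Div Ju=T\Div u$ because $\Theta$ preserves volume. So the term containing $M$ makes no contribution to (\ref{1-5}).

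(ii) Case (L) is obvious. In case (E), inequality (\ref{0-4}) and interpolation give (\ref{1-6}) for half-spaces, and hence for $\bR^n$. Part (i) extends it to bent half-spaces. For $LD$ take a partition of unity $\sum\chi_i^2=1$ of unit scale. By (\ref{1-4}) the inequality applies to each $\chi_iu$, and $a[u]-\sum a[\chi_iu]=O(\|u\|_{H^{m-1}}\|u\|_{H^m})$. This error is absorbed by interpolation, after increasing $b$.
\end{proof}

We will use the following theorem of Bogovski\u\i\ \cite[Section III.3]{Ga}:

\begin{claim}\label{1-7}
Let $P$ be a bounded connected Lipschitz domain of diameter $r$, and let $g\in L^2(P)$ have mean zero. Then $g=\Div\varphi$ with $\varphi\in H^1_0(P)$ and $r^{-1}\|\varphi\|+\|\nabla\varphi\|\le C\|g\|$. The constant is invariant under dilations of $P$ and can be chosen the same for all cells, balls and domains $LD$.
\end{claim}

\subsection{Local dimension of the spectral subspace}

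Let $\Pi$ be the spectral projector of $A=A_U$ for $(-\infty,e^{2m}]$.

\begin{proposition}\label{prop-1-2}
Let $U$ be a model set, $q$ a unit cube and $d\ge1$. Then $\Ran\Pi$ has a closed subspace of codimension at most $Cd^{n+1}$ on which
\begin{equation}
\|u\|_{H^m(U\cap q)}\le Ce^{-d}\|u\| .
\label{1-8}
\end{equation}
The same is true for the operator of the form $a$ on a torus $\bR^n/l\bZ^n$, $l\ge1$.
\end{proposition}

\begin{proof}
(i) First we show that for $u$ in the domain of $A$
\begin{equation}
\|u\|^2_{H^m(U\cap q)}\le C\|u\|_{H^{m-1}(P_q)}\bigl(\|u\|_{H^m(P_q)}+\|Au\|_{L^2(P_q)}\bigr).
\label{1-9}
\end{equation}
Take a real $\chi\in C_0^\infty(3q)$ equal to $1$ on $q$, and use $a[u,\chi^2u]=(Au,\chi^2u)$. In case (E) the left side differs from $a[\chi u]$ by $O(\|u\|_{H^{m-1}(P_q)}\|u\|_{H^m(P_q)})$, so (\ref{1-9}) follows from (\ref{1-6}).

In case (L) put $p=M^2\Div u$. Then
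\begin{equation}
(p,\Div\varphi)=(Au,\varphi)-(\nabla u,\nabla\varphi)\qquad\forall\varphi\in H^1_0(U).
\label{1-10}
\end{equation}
Let $p_*$ be the mean of $p$ over $U$ with weight $\chi^2$. This constant minimizes $\|\chi(p-p_*)\|$, so (\ref{1-7}) and (\ref{1-10}) give
$\|\chi(p-p_*)\|\le C(\|\nabla u\|_{L^2(P_q)}+\|Au\|_{L^2(P_q)})$. Since $\Div(\chi^2u)$ has integral zero,
\begin{equation*}
(p,\Div(\chi^2u))=M^{-2}\|\chi(p-p_*)\|^2+2\bigl(\chi(p-p_*),\nabla\chi\cdot u\bigr).
\end{equation*}
The first term on the right is non-negative. Hence (\ref{1-10}) with $\varphi=\chi^2u$ gives (\ref{1-9}).

(ii) Let $\epsilon>0$. Divide $P_q$ into $C(\epsilon)$ small cubes, or images of small cubes. Call $u$ \emph{balanced at} $q$ if each $\partial^\alpha u$ with $|\alpha|<m$ has mean zero on each of them. By the Poincar\'e inequality, for a fine enough division this implies
\begin{equation}
\|u\|_{H^{m-1}(P_q)}\le\epsilon^2\|u\|_{H^m(P_q)}.
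\label{1-11}
\end{equation}

(iii) We may assume that $d$ is an integer. Tile $\bR^n$ by translates $q'$ of $q$, and for $u\in\Ran\Pi$ put $X_i(q')=\|A^iu\|_{H^m(U\cap q')}$. By (\ref{1-6}), $X_i(q')\le C_0^{i+1}\|u\|$. If $A^iu$ is balanced at $q'$, then (\ref{1-9}) and (\ref{1-11}) give
\begin{equation*}
X_i(q')\le C_1\epsilon\max\bigl\{X_i(q''),X_{i+1}(q''):\ \operatorname{dist}(q',q'')\le C_1\bigr\}.
\end{equation*}
The constants $C_0,C_1$ do not depend on $\epsilon$; fix $\epsilon=(eC_0C_1)^{-1}$. Require that $u,Au,\dots,A^du$ be balanced at all $q'$ meeting $U$ within distance $Cd$ of $q$. These are $O(d^{n+1})$ continuous linear conditions. Applying the last inequality $d$ times, we get (\ref{1-8}).

On a torus the same argument applies to the periodic extension of $u$.
\end{proof}

A non-zero element of $\Ran\Pi$ cannot be balanced at all cubes of the tiling if $\epsilon$ is small, by (\ref{1-6}) and (\ref{1-11}). Hence
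\begin{equation}
N(LD,e)\le CL^n .
\label{1-12}
\end{equation}
Further, Proposition \ref{prop-1-2} implies that the singular values satisfy
\begin{equation}
s_j(1_q\partial^\alpha\Pi)\le C\exp(-cj^{1/(n+1)}),\qquad|\alpha|\le m.
\label{1-13}
\end{equation}

\subsection{Mollified counting function}

Fix a non-negative function $\rho$ of Gevrey class $2$, supported in $[-1,1]$, with integral $1$. For $0<t\le1/4$ put $\rho_t(s)=t^{-1}\rho(s/t)$ and
\begin{equation*}
f_t(\Lambda)=\int1_{\{\Lambda<e^{2ms}\}}\,e^{-ns}\rho_t(s)\,ds .
\end{equation*}
For bounded $U$ define
\begin{multline}
\cR_t(U)=\Tr f_t(A_U)-\kappa_0\mes U\\
=\int\bigl(N(U,e^s)-\kappa_0e^{ns}\mes U\bigr)e^{-ns}\rho_t(s)\,ds .
\label{1-14}
\end{multline}
For $U=LD$ and $t=L^{-2}$ the mollification is too fine to affect our asymptotics. On the other hand, we will be able to calculate $\cR_t$ only when $t$ is a small negative power of $L$. The next section connects these two values of $t$.

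\section{Removing the Mollifier: Estimates}\label{sect-2}

\subsection{Changing the domain in one cube}

\begin{proposition}\label{prop-2-1}
Let $U=LD$ and $U'=LD'$ with $D,D'\in\cD$, and let $L^{-2}\le t\le1/4$. Let $Q$ be an open cube of side $r=2^i$, $1\le r\le CL$. If $U$ and $U'$ coincide outside a compact subset of $Q$, then
\begin{equation}
|\cR_t(U)-\cR_t(U')|\le Cr^{n-1}\log^{2n+3}L .
\label{2-1}
\end{equation}
Moreover, $|\cR_t(U)|\le CL^{n-1}\log^{2n+3}L$.
\end{proposition}

\begin{proof}
(i) Let $\cV_0$ consist of the functions in $\cV(U)$ vanishing on $U\cap Q$. Let $N_0(\mu)$ be the largest dimension of a subspace of $\cV_0$ on which $a[u]-\mu^{2m}\|u\|^2$ is negative definite. By (\ref{0-3}) with $\Theta={\rm id}$, the function $N_0$ is the same for $U$ and $U'$.

Divide $Q$ dyadically. Let $Q_\iota$ be the maximal open dyadic cubes contained in $U$ with sides $l_\iota\ge1$. Unless $Q_\iota=Q$, the parent of $Q_\iota$ meets $\partial U$. So at most $C(r/l)^{n-1}$ of these cubes have side $l$, and
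\begin{equation*}
\sum_\iota l_\iota^{n-1}\le Cr^{n-1}\log L .
\end{equation*}
The set $(U\cap Q)\setminus\bigcup\bar Q_\iota$ is covered by $Cr^{n-1}$ unit cubes meeting $\partial U$. Let $\Gamma$ be the union of the closure of this set with $\partial Q$ and all $\partial Q_\iota$. The $2$-neighbourhood of $\Gamma$ is covered by $Cr^{n-1}\log L$ unit cubes.

Let $N_\iota$ be the counting function of the periodic problem in $Q_\iota$, and put $N_*=N_0+\sum N_\iota$. We claim that, with $\epsilon=L^{-n-2}$ and $B=Cr^{n-1}\log^{2n+3}L$,
\begin{equation}
N_*(e^{s-\epsilon})-B\le N(U,e^s)\le N_*(e^{s+\epsilon})+B\qquad\text{for }|s|\le1/2 .
\label{2-2}
\end{equation}

(ii) Consider the span of the eigenfunctions counted by $N(U,e^s)$. Apply Proposition \ref{prop-1-2} with $d=\log^2L$ to each cube of the above covering. We get a subspace of codimension at most $B$ on which the $H^m$ norm of $u$ in the $2$-neighbourhood of $\Gamma$ is a negligible multiple of $\|u\|$.

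Let $\chi$ vanish near $\Gamma$, equal $1$ at distance more than $1$ from $\Gamma$, and have bounded derivatives. On our subspace $\en{u-\chi u}$ is a negligible multiple of $\|u\|$, because $M\le L^3$. So $u\mapsto\chi u$ is injective and changes the Rayleigh quotient negligibly. Also $\chi u\in\cV_0\oplus\bigoplus_\iota H_0^m(Q_\iota)$, and elements of $H_0^m(Q_\iota)$ satisfy the periodic conditions. The variational principle gives the right inequality in (\ref{2-2}).

For the left inequality apply Proposition \ref{prop-1-2} on each torus, at the $O(l_\iota^{n-1})$ unit cubes near $\partial Q_\iota$, and cut off in the same way. This produces a subspace of $H_0^m(Q_\iota)$ of dimension at least $N_\iota(e^{s-\epsilon})-Cl_\iota^{n-1}d^{n+1}$, on which the Rayleigh quotient is below $e^{2ms}$. These subspaces and $\cV_0$ lie in $\cV(U)$ and live on disjoint sets, so the dimensions add. This proves (\ref{2-2}).

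(iii) Counting lattice points gives
\begin{equation*}
N_\iota(\mu)=\kappa_0\mu^nl_\iota^n+O(l_\iota^{n-1})\qquad\text{for }\mu\asymp1 .
\end{equation*}
Indeed, in case (E) the $2m$-th roots of the ordered eigenvalues of the symbol are Lipschitz, positively homogeneous of degree $1$ and comparable to $|\xi|$. In case (L) the sets in question are balls of bounded radius.

Integrate (\ref{2-2}) against $e^{-ns}\rho_t(s)$. Since $N_*\le CL^n$, a shift by $\epsilon$ changes the integral by at most $CL^n\epsilon/t\le C$. Therefore
\begin{equation*}
\cR_t(U)=\int N_0(e^s)e^{-ns}\rho_t(s)\,ds-\kappa_0\mes(U\setminus Q)+O(B).
\end{equation*}
The two explicit terms are the same for $U'$, which proves (\ref{2-1}). They vanish if $Q\supset U$, which proves the last assertion.
\end{proof}

\subsection{Random deformations}

Fix a non-negative $\phi\in C_0^\infty((-1,1)^n)$ with $\sum_{z\in\bZ^n}\phi(x-z)=1$. Let $Z_j$ be the finite set of $z$ for which the support of $\phi(2^j\cdot-z)$ meets $\bar\Omega$. Take $h_j\in(0,1]$ with $\sum_jh_j2^{jk'}<\infty$ for every finite $k'\le k$, and put
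\begin{equation}
\zeta(x)=\sum_{j\ge1}h_j\sum_{z\in Z_j}\omega_{jz}\,\phi(2^jx-z),
\label{2-3}
\end{equation}
where the $\omega_{jz}$ are independent and uniformly distributed in $[-1,1]$. The law of $\zeta$ is a compactly supported measure on $C^k(\bar\Omega)$. Let $\cL=\{\sqrt i:i=2,3,\dots\}$.

\begin{proposition}\label{prop-2-2}
Let $j=j(L)\to\infty$ and $t=t(L)$ satisfy $2^j\le L$ and $L^{-2}\le t\le h_j$ for large $L$. Then for almost every $\eta\in\cU^k$ and every compact $\fK\subset\fA$, the inequality
\begin{equation}
|\cR_{L^{-2}}(L\Omega_\eta)-\cR_t(L\Omega_\eta)|\le L^{n-1}\bigl(2^{-j(n-1)/2}+t/h_j\bigr)\log^{2n+5}L
\label{2-4}
\end{equation}
holds for all $a\in\fK$ once $L\in\cL$ is large enough. The same is true in case {\rm(L)} with $M=L^3$.
\end{proposition}

\begin{proof}
(i) The left side of (\ref{2-4}) equals $|\Tr(f_{L^{-2}}-f_t)(A_{L\Omega_\eta})|$. It is continuous in $\eta$, since by (\ref{0-3}) the problem pulls back to one on $\cV(\Omega)$ with continuously varying coefficients. It suffices to consider countably many $\fK$ exhausting $\fA$. So the exceptional set is Borel. We must show that for any fixed $\eta_0\in C^k(\bar\Omega)$ the function $\eta=\eta_0+\zeta$ almost surely does not belong to it.

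Let $\zeta_{\le J}$ be the part of (\ref{2-3}) with $j\le J$. Let $\cK_J$ be the set of all possible sums of the remaining terms when we allow $|\omega_{jz}|\le2$. The sets $\cK_J$ are compact and shrink to $0$. Hence, if $\eta\in\cU^k$, then $\eta_0+\zeta_{\le J}+\cK_J\subset\cU^k$ for some $J$. By Fubini's theorem we may fix $J$ and $\zeta_{\le J}$ with this property, and use this compact set to define $\cD$.

(ii) Take $L$ large, so that $j=j(L)>J$, and fix the form $a$. Freeze all random variables except $\omega=(\omega_{jz})_{z\in Z_j}$, and write $U(\omega)=L\Omega_\eta$ for $\omega\in[-2,2]^{Z_j}$. Below $\bE$ and $\bP$ refer to $\omega$ only.

When one variable $\omega_{jz}$ varies, the boundary of $U(\omega)$ moves continuously and stays fixed outside a cube of side $C2^{-j}L$. So $U(\omega)$ itself does not change outside this cube. It does not change at all unless the support of $\phi(2^j\cdot-z)$ meets $\partial\Omega$, which happens for at most $C2^{j(n-1)}$ indices $z$. By Proposition \ref{prop-2-1}, for $L^{-2}\le t'\le1/4$ the oscillation of $\cR_{t'}(U(\omega))$ in the variable $\omega_{jz}$ is at most $\beta_z$, where
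\begin{equation}
\sum_z\beta_z\le B,\qquad\Bigl(\sum_z\beta_z^2\Bigr)^{1/2}\le2^{-j(n-1)/2}B,\qquad B=CL^{n-1}\log^{2n+3}L .
\label{2-5}
\end{equation}
McDiarmid's inequality \cite{McD} states that a function $F$ of independent variables with such oscillations satisfies $\bP\bigl(|F-\bE F|>v(\sum\beta_z^2)^{1/2}\bigr)\le2e^{-2v^2}$ for $v>0$. Thus, outside an event of probability $2e^{-2\log^2L}$,
\begin{equation}
|\cR_{t'}(U)-\bE\cR_{t'}(U)|\le2^{-j(n-1)/2}B\log L .
\label{2-6}
\end{equation}

(iii) Now we compare the means. Because the functions $\phi(2^j\cdot-z)$ sum to $1$, adding $s/h_j$ to all coordinates of $\omega$ replaces $U(\omega)$ by exactly $e^sU(\omega)$. Let $|s|\le h_j$, and reduce each shifted coordinate modulo $2$ to $[-1,1]$. The resulting vector has the same law as $\omega$. Each coordinate is altered by this reduction with probability $|s|/2h_j$. So by (\ref{2-5})
\begin{equation}
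|\bE\cR_{t'}(e^sU)-\bE\cR_{t'}(U)|\le B|s|/h_j .
\label{2-7}
\end{equation}
On the other hand, (\ref{1-1}) and (\ref{1-14}) give
\begin{equation*}
\int\cR_{L^{-2}}(e^sU)e^{-ns}\rho_t(s)\,ds=\int\cR_t(e^sU)e^{-ns}\rho_{L^{-2}}(s)\,ds .
\end{equation*}
Take expectations and apply (\ref{2-7}) on both sides. Both weights have integral $1+O(t)$, and $|\cR_{t'}(U)|\le B$. Hence
\begin{equation}
|\bE\cR_{L^{-2}}(U)-\bE\cR_t(U)|\le CBt/h_j .
\label{2-8}
\end{equation}

(iv) By (\ref{2-6}) and (\ref{2-8}), for fixed $a$ and large $L$ inequality (\ref{2-4}) holds with half of its right side, outside an event of probability $4e^{-2\log^2L}$. This is summable over $\cL$, so the Borel--Cantelli lemma settles case (L).

In case (E), replacing $a$ by $a'\in\fK$ moves the eigenvalues below $e^{2m}$ by $O(|a-a'|)$, by (\ref{1-6}) and the variational principle. In view of (\ref{1-12}), the left side of (\ref{2-4}) changes by $O(L^{n+2}|a-a'|)$. So it is enough to consider $a$ in an $L^{-n-2}$-net of $\fK$. Such a net has $O(L^C)$ points, and the probabilities remain summable.
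\end{proof}

\section{Calculations}\label{sect-3}

In this section, up to its last subsection, the domain is arbitrary.

\subsection{Comparison of spectral densities}

\subsubsection{}
Operators in $L^2(U)$ are extended by zero to $L^2(\bR^n)$. Put $R_U=(A_U+b)^{-1}$; then $0\le R_U\le1$. We can write $f_t(A_U)=g(R_U)$ and $f_t'(A_U)=\tilde g(R_U)$, with $g,\tilde g\in C_0^\infty((0,\infty))$ independent of $U$ and
\begin{equation}
(1+|\tau|)\,|\hat g(\tau)|+|\hat{\tilde g}(\tau)|\le Ce^{-c\sqrt{t|\tau|}} .
\label{3-1}
\end{equation}
Indeed, take $\tilde g(x)=f'_t(x^{-1}-b)$, and let $g(x)$ be $f_t(x^{-1}-b)$ multiplied by a fixed Gevrey cutoff equal to $1$ on $[0,1]$. Apart from the contribution of this cutoff, $g'$ and $\tilde g$ have the form $t^{-1}G((x-x_0)/t)$ with $x_0=(1+b)^{-1}$. Analytic changes of variable preserve the Gevrey class, so $G$ has uniformly bounded support and $|G^{(i)}|\le C^{i+1}(i!)^2$. This gives (\ref{3-1}).

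By (\ref{1-13}), $1_q\Pi$ is of trace class. So there is a locally integrable function $e_U$ with $\Tr(\psi f_t(A_U))=\int\psi e_U\,dx$ for bounded compactly supported $\psi$, and $\int_q|e_U|\le C$ for every unit cube. Note that $e_{\bR^n}=\kappa_0$. The integral over $q$ of the modulus of such a density is bounded by the corresponding trace norm, and we have

\begin{claim}\label{3-2}
An operator of norm at most $\beta$ whose singular values satisfy a bound of the form (\ref{1-13}) has trace norm at most $C\beta\log^{n+1}(2+\beta^{-1})$.
\end{claim}

\begin{proposition}\label{prop-3-1}
Let $q$ be a unit cube with centre $y$, and let model sets $U,U'$ coincide in $B(y,d)$. Then
\begin{equation}
\|1_q(f_t'(A_U)-f_t'(A_{U'}))\|+\int_q|e_U-e_{U'}|\,dx\le Ct^{-1}e^{-c\sqrt{td/M}} .
\label{3-3}
\end{equation}
\end{proposition}

\begin{proof}
We may assume $d\ge CM$. Let $\psi=\epsilon dM^{-1}\chi_1((x-y)/d)$, where $\chi_1\in C_0^\infty(B(0,1/2))$ is real and equals $1$ on $B(0,1/4)$. The derivatives of $\psi$ of orders $1,\dots,m$ are $O(\epsilon/M)$. So for a small constant $\epsilon$
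\begin{equation}
\Re\fb_U[e^{-\psi}v,e^\psi v]\ge c\en v^2\qquad\forall v\in\cV(U).
\label{3-4}
\end{equation}
Taking $v=e^\psi R_UF$ we get $\|e^\psi R_Ue^{-\psi}\|\le C$. Hence $\|e^\psi e^{isR_U}e^{-\psi}\|\le e^{C|s|}$.

Next let $u=R_UF$ and $u'=R_{U'}F$. Let $\chi\in C_0^\infty(B(y,d))$ be a real cutoff of scale $d$, equal to $1$ on $B(y,3d/4)$. By (\ref{0-3}), $v=e^\psi\chi(u-u')$ belongs to both $\cV(U)$ and $\cV(U')$, and $\fb[u-u',\chi e^\psi v]=0$. So $\fb_U[e^{-\psi}v,e^\psi v]$ consists only of terms containing a derivative of $\chi$. These derivatives are $O(1/M)$, and $\psi=0$ on their support. Thus (\ref{3-4}) gives $\en v^2\le C\|F\|\,\en v$. Since $\psi=0$ where $\chi\ne1$, we conclude that $\|e^\psi(R_U-R_{U'})\|\le C$.

Now multiply the identity
\begin{equation*}
e^{i\tau R_U}-e^{i\tau R_{U'}}=i\int_0^\tau e^{isR_U}(R_U-R_{U'})e^{i(\tau-s)R_{U'}}\,ds
\end{equation*}
by $e^\psi$ on the left. As $\psi=\epsilon d/M$ on $q$, we obtain
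\begin{equation*}
\|1_q(e^{i\tau R_U}-e^{i\tau R_{U'}})\|\le\min\bigl(2,\,Ce^{C|\tau|-\epsilon d/M}\bigr).
\end{equation*}
Integrate against (\ref{3-1}), splitting the integral at $|\tau|=cd/M$. This bounds the operator norms for both $f_t$ and $f'_t$. The bound for the densities follows from (\ref{3-2}), with a smaller $c$.
\end{proof}

\subsubsection{}
Next we straighten the boundary.

\begin{proposition}\label{prop-3-2}
Let $U=\Theta(H)$ with $\Theta$ satisfying $(\ref{1-3})$. Then for every unit cube $q$
\begin{equation*}
\int_q|e_U\circ\Theta-e_H|\,dx\le C\varepsilon t^{-1}\log^{n+1}(2+t/\varepsilon).
\end{equation*}
\end{proposition}

\begin{proof}
The operator $T$ of Proposition \ref{prop-1-1} is unitary. By (\ref{1-5}), for $v\in\cV(U)$
\begin{equation*}
\fb_H[JR_UF-R_HTF,\,Jv]=(F,v)-(TF,Jv)+O(\varepsilon\|F\|\,\en v)=O(\varepsilon\|F\|\,\en v).
\end{equation*}
Since $J$ is onto, (\ref{1-6}) gives $\|JR_U-R_HT\|\le C\varepsilon$. Hence $\|TR_UT^{-1}-R_H\|\le C\varepsilon$, and
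\begin{equation*}
\|Tf_t(A_U)T^{-1}-f_t(A_H)\|\le C\varepsilon\int|\tau\hat g(\tau)|\,d\tau\le C\varepsilon/t .
\end{equation*}
The set $\Theta(q)$ is covered by a bounded number of unit cubes, so (\ref{3-2}) applies.
\end{proof}

\subsection{The half-space}

Let $H=\{x\cdot\nu>0\}$. By translation invariance, $e_H(x)=\kappa_0+w_{\nu,t}(x\cdot\nu)$ in $H$. Comparing $H$ with $\bR^n$ by Proposition \ref{prop-3-1}, we get
\begin{equation}
\int_d^{d+1}|w_{\nu,t}(r)|\,dr\le C\min\bigl(1,\,t^{-1}e^{-c\sqrt{td/M}}\bigr).
\label{3-5}
\end{equation}
Put $I_t=\int e^{-s}\rho_t(s)\,ds=1+O(t)$ and
\begin{equation}
\kappa_1(\nu)=I_t^{-1}\int_0^\infty w_{\nu,t}(r)\,dr .
\label{3-7}
\end{equation}

\begin{proposition}\label{prop-3-3}
The number $\kappa_1(\nu)$ does not depend on $t$ and is continuous in $\nu$.
\end{proposition}

\begin{proof}
Let $\kappa_0+w(x\cdot\nu)$ be the density of the spectral projector of $A_H$ for $(-\infty,1)$. Put $W(r)=\int_0^rw$. By dilation, $w_{\nu,t}(r)=\int w(e^sr)\rho_t(s)\,ds$. Hence
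\begin{equation*}
\int_0^rw_{\nu,t}=(\cM_tW)(r),\qquad\text{where }\ (\cM_tW)(r)=\int e^{-s}W(e^sr)\rho_t(s)\,ds .
\end{equation*}
The operators $\cM_t$ and $\cM_{t'}$ commute. Letting $r\to\infty$ in $\cM_{t'}\cM_tW=\cM_t\cM_{t'}W$ gives $I_{t'}\int_0^\infty w_{\nu,t}=I_t\int_0^\infty w_{\nu,t'}$.

Continuity follows from (\ref{3-5}) and from Proposition \ref{prop-3-2} applied to a small rotation $\Theta$.
\end{proof}

\subsection{The boundary layer}

\begin{proposition}\label{prop-3-4}
Let $U=LD$ and $M^2t^{-3}\le L$. Then
\begin{equation}
\cR_t(U)-I_t\int_{\partial U}\kappa_1(\nu)\,dS\lesssim L^{n-2}M^2t^{-3}.
\label{3-8}
\end{equation}
\end{proposition}

\begin{proof}
(i) We have $\cR_t(U)=\int_U(e_U-\kappa_0)\,dx$. Put $\ell=Mt^{-1}\log^3L$, so that $\ell\ll L$. The functions $\theta_z(y)=\phi(y/\ell-z)$ form a partition of unity on $\partial U$ with $O((L/\ell)^{n-1})$ non-zero elements. Take a smooth $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define $\psi_z$ on $\bar U$ by
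\begin{equation*}
\psi_z(y+r\nu(y))=\theta_z(y)\chi(r/\ell),\qquad y\in\partial U,\quad0\le r\le2\ell,
\end{equation*}
and by zero elsewhere. Its Lipschitz constant is $O(1/\ell)$.

The function $1-\sum\psi_z$ is supported at distance at least $\ell$ from $\partial U$. Its contribution to $\cR_t(U)$ is negligible, by Proposition \ref{prop-3-1} with $U'=\bR^n$.

(ii) Fix $z$ and any $y\in\supp\theta_z$. Apply (\ref{1-4}) at $y$ with $C\ell$ in place of $\ell$, where $C$ is so large that the ball contains the $\ell$-neighbourhood of $\supp\psi_z$. By Proposition \ref{prop-3-1} we may replace $e_U$ by $e_{\Theta(H)}$ on $\supp\psi_z$, with a negligible error. Proposition \ref{prop-3-2} with $\varepsilon=C\ell/L$, applied to $O(\ell^n)$ cubes, then gives
\begin{equation*}
\int_U\psi_z(e_U-\kappa_0)\,dx-\int_H\psi_z(\Theta(x))\,w_{\nu(y),t}(x_n)\,dx\lesssim\ell^{n+1}(Lt)^{-1}.
\end{equation*}
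Put $y'=\Theta(x',0)$, so that $\Theta(x)=y'+x_n\nu(y)$. In the relevant region this point is within $O(\ell^2/L)$ of $y'+x_n\nu(y')$. Hence
\begin{equation*}
\psi_z(\Theta(x))=\theta_z(y')\chi(x_n/\ell)+O(\ell/L).
\end{equation*}
Also $dS(y')=(1+O(\ell/L))\,dx'$. By (\ref{3-5}) these errors contribute $O(\ell^{n+1}/L)$, and the factor $\chi(x_n/\ell)$ can be dropped with a negligible error. Thus
\begin{equation*}
\int_U\psi_z(e_U-\kappa_0)\,dx-I_t\,\kappa_1(\nu(y))\int\theta_z\,dS\lesssim\ell^{n+1}(Lt)^{-1}.
\end{equation*}

(iii) Average this over $y$ with respect to the probability measure proportional to $\theta_z\,dS$, and then sum over $z$. The total error is $\lesssim L^{n-2}\ell^2t^{-1}$, which is (\ref{3-8}).
\end{proof}

\subsection{Conclusion}\label{sect-3-4}

\begin{proof}[Proof of Theorem \ref{thm-0-2}]
Combine Propositions \ref{prop-2-2} and \ref{prop-3-4} in case (E). If $j(L)$ and $t(L)$ satisfy their hypotheses, then for almost every $\eta$, all $a\in\fA$ and $L\in\cL$
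\begin{multline}
\Tr f_{L^{-2}}(A_{L\Omega_\eta})-\kappa_0L^n\mes\Omega_\eta-L^{n-1}\int_{\partial\Omega_\eta}\kappa_1\,dS\\
\lesssim L^{n-1}\bigl(2^{-j(n-1)/2}+t/h_j+t^{-3}L^{-1}\bigr).
\label{3-9}
\end{multline}
The trace here lies between the two numbers $(1\pm CL^{-2})N(\Omega_\eta,Le^{\pm L^{-2}})$. Given a large $\lambda$, apply (\ref{3-9}) at points $L_\pm\in\cL$ with $\lambda^{-1/2}\le\pm(L_\pm-\lambda)\le2\lambda^{-1/2}$. Since $N$ is monotone, ${\sf R}(\Omega_\eta,\lambda)$ is estimated by the right side of (\ref{3-9}) at $L_\pm$, plus $O(\lambda^{n-3/2})$. It remains to choose the parameters.

(i) Let $\delta=(n-1)/(6k+4(n-1))$ and
\begin{equation*}
h_j=j^{-2}2^{-jk},\qquad2^j\asymp L^{2\delta/(n-1)},\qquad t=L^{-(1-\delta)/3}.
\end{equation*}
Then each of the three terms in parentheses in (\ref{3-9}) is $\lesssim L^{-\delta}$.

(ii) Increasing $\Psi$, we may assume that it is non-decreasing and at least $\exp\sqrt{\log\lambda}$. Let $j(L)$ be the least $j$ with $2^{j(n-1)/2}\ge\Psi(2L)^2$. Then $j(L)\to\infty$ and $j(L)=o(\log L)$. Let $L_j$ be the least $L\in\cL$ with $j(L)\ge j$, and put
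\begin{equation}
h_j=L_j^{-1/20},\qquad t=L^{-1/10}.
\label{3-10}
\end{equation}
Since $j=o(\log L_j)$, the sequence $h_j$ decays faster than any power of $2^{-j}$, as (\ref{2-3}) requires. Also $h_{j(L)}\ge L^{-1/20}$. So the expression in parentheses in (\ref{3-9}) is $O(\Psi(2L)^{-2})$, and one factor $\Psi$ absorbs the logarithms.
\end{proof}

\section{Incompressible Case}\label{sect-4}

In this section we are in case (L), and a superscript indicates the value of $M$.

\subsection{Penalization}

\begin{proposition}\label{prop-4-1}
Let $U=LD$, $M=L^3$ and $e^{-1}\le\mu\le e$. Then
\begin{equation*}
N^\St(U,\mu)\le N^M(U,\mu)\le N^\St(U,\mu+CL^{-2}).
\end{equation*}
\end{proposition}

\begin{proof}
The first inequality is the variational principle. If $u$ lies in the span of the eigenfunctions counted by $N^M(U,\mu)$, then $\|\Div u\|\le CM^{-1}\|u\|$. Let $\varphi\in H_0^1(U)$ be the solution of $\Div\varphi=\Div u$ of least $H^1$ norm. It depends linearly on $u$, and $\|\varphi\|_{H^1}\le CL^{-2}\|u\|$ by (\ref{1-7}). Use $u-\varphi$ as a trial function for the Stokes operator.
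\end{proof}

Proposition \ref{prop-2-2} applies to $M=L^3$, but Proposition \ref{prop-3-4} does not, because the boundary layer thickens in proportion to $M$. This is compensated by the following bound for the pressure.

\begin{proposition}\label{prop-4-2}
Let $U=LD$. For every unit cube $q$, the Hilbert--Schmidt norm of $1_q\Div\Pi$ is $\lesssim M^{-2}$.
\end{proposition}

\begin{proof}
Let $u\in\Ran\Pi$, $\|u\|=1$, and $p=M^2\Div u$. By (\ref{1-10}), $|(p,\Div\varphi)|\le C\|\varphi\|_{H^1}$. Let $P\subset U$ be a cell, a ball or $U$ itself, of diameter $r\ge c$, and let $p_P$ be the mean of $p$ over $P$. Then (\ref{1-7}) gives $\|p-p_P\|_{L^2(P)}\le Cr$.

Moving away from the boundary, we join $P_q$ to $U$ by a chain of $O(\log L)$ such sets. Two consecutive sets have diameters of the same order $r\ge c$, and their intersection has measure at least $cr^n$. So their means differ by at most $Cr^{1-n/2}\le C$. Since $p_U=0$, we get $\|p\|_{L^2(P_q)}\le C\log L$.

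Thus $\|1_q\Div\Pi\|\le CM^{-2}\log L$. It remains to use (\ref{1-13}) and $M\le L^3$.
\end{proof}

\begin{proposition}\label{prop-4-3}
Let $U=LD$, $L^{-1}\le t\le1/4$ and $1\le M\le M'\le L^3$. Then
\begin{equation}
\cR_t^{M'}(U)-\cR_t^M(U)\lesssim L^{n-1}t^{-2}M^{-1}.
\label{4-1}
\end{equation}
\end{proposition}

\begin{proof}
The forms (\ref{1-2}) depend analytically on $M$ and have a common domain. If $\Lambda_i$, $u_i$ are the eigenvalues and orthonormal eigenfunctions, first order perturbation theory gives
\begin{equation*}
M\partial_M\cR^M_t(U)=\int_U(G_U-G_{\bR^n})\,dx,\qquad G_U=2M^2\sum_if_t'(\Lambda_i)|\Div u_i|^2 .
\end{equation*}
Here $G_U$ is obtained from the kernel of $2M^2f'_t(A_U)$ by taking the divergence in both variables and restricting to the diagonal. The Fourier transform shows that the same construction in $\bR^n$ gives $G_{\bR^n}=M\partial_M\kappa_0^M$. Since
\begin{equation}
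\kappa_0^M=\kappa_0^\St\bigl(1+(n-1)^{-1}(1+M^2)^{-n/2}\bigr),
\label{4-2}
\end{equation}
we have $G_{\bR^n}=O(M^{-2})$.

Put $\ell=Mt^{-1}\log^3L$. At most $CL^{n-1}\ell$ cubes of the unit lattice meet $U$ within distance $\ell$ of $\partial U$. By Proposition \ref{prop-4-2} and $|f_t'|\le C/t$, each of them contributes $\lesssim t^{-1}M^{-2}$.

Let $q$ be any other cube meeting $U$. By (\ref{3-3}), the operator $1_{3q}(f'_t(A_U)-f'_t(A_{\bR^n}))$ has negligible norm. By interior elliptic estimates, each fixed derivative of either kernel is bounded on $3q\times3q$ by a power of $L$. By interpolation, each fixed derivative of the difference of the kernels is negligible on $q\times q$. So $q$ makes a negligible contribution.

Hence $M\partial_M\cR_t^M(U)\lesssim L^{n-1}t^{-2}M^{-1}$. Integration gives (\ref{4-1}).
\end{proof}

\subsection{Passage to the limit}

By rotation invariance, $\kappa_1^M$ does not depend on $\nu$.

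\begin{corollary}\label{cor-4-4}
The limit $\kappa_1^\St=\lim_{M\to\infty}\kappa_1^M$ exists. For $U=LD$, $M=L^3$ and $L^{-1/7}\le t\le1/4$,
\begin{equation}
\cR_t^M(U)-I_t\,\kappa_1^\St\mes_{n-1}\partial U\lesssim L^{n-1}\,t^{-7/3}L^{-1/3}.
\label{4-3}
\end{equation}
\end{corollary}

\begin{proof}
First let $M$ be any large number and $M\le M'\le2M$. Apply (\ref{3-8}) and (\ref{4-1}) with the unit ball as $D$, $t=1/4$ and $L=M^{10}$. We get $|\kappa_1^{M'}-\kappa_1^M|\le CM^{-1}\log^KM$. So the limit exists, and $\kappa_1^M-\kappa_1^\St$ satisfies the same bound.

Now use (\ref{4-1}) to pass from $L^3$ to $M_0=(tL)^{1/3}$, and apply (\ref{3-8}) with $M_0$. This is allowed because $t\ge L^{-1/7}$. Both relative errors, $t^{-2}M_0^{-1}$ and $M_0^2t^{-3}L^{-1}$, equal $t^{-7/3}L^{-1/3}$. Replacing $\kappa_1^{M_0}$ by $\kappa_1^\St$ costs no more.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-0-3}]
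(i) Combine Proposition \ref{prop-2-2} in case (L) with (\ref{4-2}) and (\ref{4-3}). For $M=L^3$ we obtain (\ref{3-9}) with the coefficients $\kappa_0^\St$, $\kappa_1^\St$, and with $t^{-7/3}L^{-1/3}$ in place of $t^{-3}L^{-1}$. By Proposition \ref{prop-4-1} the trace lies between the numbers $(1\pm CL^{-2})N^\St(\Omega_\eta,L\pm CL^{-1})$. So the argument of Subsection \ref{sect-3-4} applies.

For $k<\infty$ take $\delta=(n-1)/(14k+10(n-1))$ and
\begin{equation*}
h_j=j^{-2}2^{-jk},\qquad2^j\asymp L^{2\delta/(n-1)},\qquad t=L^{-(1-3\delta)/7}.
\end{equation*}
All three error terms are then $\lesssim L^{-\delta}$. For $k=\infty$ take (\ref{3-10}); the new error term equals $L^{-1/10}$.

(ii) It remains to prove (\ref{0-9}). By (\ref{4-3}) with $t=1/4$ and Proposition \ref{prop-4-1}, in any smooth domain where $N^\St$ has two-term asymptotics, its second coefficient is $\kappa_1^\St$ times the area of the boundary. We use the unit ball, whose Stokes spectrum is known explicitly \cite{LR}. Let $Z_\alpha$ be the number of zeros of the Bessel function $J_\alpha$ in $(0,\lambda)$, and let $N^\Delta$ be the counting function of the Dirichlet Laplacian in the ball.

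For $n=2$ we have $N^\Delta=Z_0+2\sum_{l\ge1}Z_l=\lambda^2/4-\lambda/2+o(\lambda)$, and
\begin{equation*}
N^\St=Z_1+2\sum_{l\ge2}Z_l=N^\Delta-2\lambda/\pi+O(1).
\end{equation*}
Hence $2\pi\kappa_1^\St=-1/2-2/\pi$.

For $n=3$ the function $N^\Delta=\sum_{l\ge0}(2l+1)Z_{l+1/2}$ has second term $-\lambda^2/4$, and
\begin{equation*}
N^\St=\sum_{l\ge1}(2l+1)(Z_{l+1/2}+Z_{l+3/2})=2N^\Delta-2\sum_{l\ge0}Z_{l+1/2}+O(\lambda).
\end{equation*}
Since $Z_\alpha$ is monotone in $\alpha$, comparison with the disc shows that the last sum is $\lambda^2/8+O(\lambda)$. Hence $4\pi\kappa_1^\St=-3/4$.
\end{proof}

\end{document}
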